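\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}_p}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mpsc}{\mathcal{M}^{+}}
\DeclareMathOperator{\psc}{PSC}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Concordance and the moduli space]{Positive scalar curvature, concordance and the moduli space in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
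We show that concordant metrics of positive scalar curvature (psc) on a $4$--manifold need not be isotopic, even after one of them is changed by a diffeomorphism. For every $n$ we construct a closed spin $4$--manifold with torsion-free fundamental group, and $n$ mutually concordant psc metrics on it which lie in different components of the moduli space. These components merge after one connected sum with $S^2\times S^2$. They are distinguished by a new isotopy invariant, which is a Lagrangian sublattice of the intersection form. It is constructed from minimal hypersurfaces, and uses no gauge theory.
\end{abstract}

\maketitle

\section{Introduction}

Two metrics of positive scalar curvature on a closed manifold $X$ are \emph{isotopic} if they are joined by a path in the space $\psc(X)$ of such metrics. They are \emph{concordant} if they are the boundary values of a psc metric on $X\times[0,1]$ which is a product near the boundary. Isotopic metrics are concordant, and the classical index-theoretic obstructions to isotopy are already obstructions to concordance; see \cite{RS}. Ruberman \cite{Rub} used $1$--parameter Seiberg--Witten theory to show that the two relations differ in dimension $4$. His method has been developed extensively \cite{AKMR,Kon,AR}, and Kang, Park and Taniguchi \cite{KPT} recently proved that $\psc(S^4)$ is disconnected. In all of this work, the non-isotopic metrics are pull-backs of a single metric by diffeomorphisms. They therefore define the same point of the moduli space $\mpsc(X)=\psc(X)/\diff(X)$.

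Components of the moduli space have been found by different means. Ruberman \cite{Rub} gave non-orientable $4$--manifolds for which $\mpsc$ has arbitrarily many components, and Mrowka, Ruberman and Saveliev \cite{MRS} gave orientable ones. In both cases the components are separated by $\eta$--invariants, and these also obstruct concordance (see \cite{KRS} for the second case). So the two groups of results leave a basic question unanswered. Is the difference between concordance and isotopy in dimension $4$ entirely due to the diffeomorphism group? In other words, do concordant metrics always lie in the same component of $\mpsc$?

We show that they do not. Our main result, Theorem~\ref{main}, provides closed spin $4$--manifolds on which a single concordance class meets as many components of $\mpsc$ as we please. No concordance invariant can tell these components apart. They are also unstable, in that they coalesce after a connected sum with $S^2\times S^2$. To our knowledge, they are the first components of the moduli space of a $4$--manifold to be detected by something other than an invariant of concordance.

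In the first part of the paper we construct the invariant. By the work of Schoen and Yau \cite{SY} and Perelman \cite{Per}, a class $a\in H^1(X;\Z)$ on a psc $4$--manifold is dual to a minimal hypersurface built from spherical space forms and copies of $S^1\times S^2$. If $\pi_1(X)$ is torsion-free, the $2$--spheres in this hypersurface give integral lifts of the cup products of $a$ with mod $p$ classes. We stretch the metric across such hypersurfaces, for one class $a$ after another, and find that all of these lifts have zero intersection with each other. When there are enough of them they determine a Lagrangian sublattice of the intersection form. The hypersurfaces jump as the metric varies, but the Lagrangian does not. Minimal hypersurfaces were used to decompose an individual psc $4$--manifold by Bamler, Li and Mantoulidis \cite{BLM}. Our construction is also guided by Gromov's principle \cite{Gro} that such a manifold resembles a $2$--complex on a large scale, which is established in the preprint \cite{OAI}. We do not use either result; what we need, and what is new here, is a statement about paths of metrics.

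In the second part we calculate the invariant for the boundary of a $5$--dimensional thickening of a $2$--complex. It recovers the \emph{bias} of the complex, a homotopy invariant due to Metzler \cite{Met} and Sieradski \cite{Sie}. Kreck and Schafer \cite{KS}, and later Hambleton and Nicholson \cite{HN}, used the bias to show that such boundaries can fail to be homotopy equivalent. We need the opposite behavior, and construct $2$--complexes of different bias whose thickenings have the same smooth boundary. Our examples have infinite fundamental group, and we do not settle the question in \cite{Rub} of whether $\mpsc$ can be disconnected for a simply connected $4$--manifold.

\section{A Lagrangian associated to a metric}\label{sec:invariant}

\begin{notation}
Throughout, $X$ is a closed connected oriented smooth $4$--manifold and $p$ is a prime. We write
$$
\HH(X)=H^2(X;\Z)/\text{torsion}=\Hom(H_2(X;\Z),\Z),
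$$
with its intersection form. A \emph{Lagrangian} is an isotropic direct summand of $\HH(X)$ of rank $b_2(X)/2$. Reduction mod $p$ maps $\HH(X)$ to $\Hom(H_2(X;\Z),\F)$, with kernel $p\HH(X)$. Let
$$
U(X)\subset \Hom(H_2(X;\Z),\F)
$$
be the subspace spanned by the products $a\cup\xi$ with $a\in H^1(X;\Z)$ and $\xi\in H^1(X;\F)$.

The scalar curvature of $g$ is $R_g$, and $\RR(X)$ is the space of metrics with $R_g>1$. By rescaling, $\pi_0\RR(X)=\pi_0\psc(X)$. We say that $g'$ \emph{dominates} $g$ if $g'\ge g$ as quadratic forms.
\end{notation}

\begin{defn}
The manifold $X$ is \emph{tight} (at $p$) if $\pi_1(X)$ is torsion-free and $\dim U(X)=b_2(X)/2$.
\end{defn}

\begin{theorem}\label{welldef}
Let $X$ be tight. Each psc metric $g$ on $X$ determines a Lagrangian $L(g)\subset\HH(X)$ whose reduction mod $p$ is $U(X)$. It depends only on the isotopy class of $g$, and $L(f^*g)=f^*L(g)$ for every diffeomorphism $f$.
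\end{theorem}

We define $L(g)$ first for metrics that are large in enough directions.

\begin{defn}
A \emph{band} in $X$ is an open set $N$ together with a proper smooth function $\varphi\colon N\to(0,1)$. It is \emph{long} for a metric $g$ if $\sup_N|d\varphi|_g<1/20$.
\end{defn}

The generator of $H^1_c((0,1);\Z)$ pulls back to a class in $H^1_c(N;\Z)$. Multiplying by this class and extending by zero gives an $H^*(X)$--linear map
$$
j_N\colon H^i(N)\to H^{i+1}(X),
$$
with integral or mod $p$ coefficients. We say that $N$ \emph{resolves} $a\in H^1(X;\Z)$ if, for every $\xi\in H^1(X;\F)$, the product $a\cup\xi$ is the reduction of $j_N(\eta)$ for some $\eta\in H^1(N;\Z)$. By linearity, this is the case whenever
\begin{equation}\label{criterion}
a\in j_N\big(H^0(N;\Z)\big)\quad\text{and every $\xi|_N$ lifts to an integral class.}
\end{equation}

Scalar curvature constrains long bands through Gromov's cube inequality \cite[\S3.8]{Gro}; see \cite{WXY} for a proof by the Dirac operator in the spin case. We use it in the following form. Let $P$ be a compact oriented Riemannian $4$--manifold with corners and with scalar curvature at least $1$, and let $P\to[0,1]^4$ be a face-preserving map of non-zero degree. If $d_i$ is the distance between the preimages of the $i$th pair of opposite faces, then
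\begin{equation}\label{cube}
\sum_{i=1}^4 d_i^{-2}\ \ge\ \frac1{3\pi^2}.
\end{equation}

\begin{lemma}\label{orthogonal}
Let $g\in\RR(X)$, and let $(N,\varphi)$ and $(N',\varphi')$ be long bands for $g$. Then $j_N(\eta)\cdot j_{N'}(\eta')=0$ for all $\eta\in H^1(N;\Z)$ and $\eta'\in H^1(N';\Z)$.
\end{lemma}

\begin{proof}
Represent $\eta,\eta'$ by smooth maps $\theta,\theta'$ to the circle. Up to sign, the intersection number is the degree of the proper map
$$
(\varphi,\varphi',\theta,\theta')\colon N\cap N'\to(0,1)^2\times T^2 .
$$
Pulling back the covering $\R^2\to T^2$ gives a proper map of the same degree from a covering space of $N\cap N'$ to $(0,1)^2\times\R^2$. Fix a closed square in $(0,1)^2$ whose sides have length greater than $19/20$. Over this square $d\theta$ and $d\theta'$ are bounded. Multiply the square by a very large square in $\R^2$, and let $P$ be the preimage of the resulting box. For generic choices, $P$ is a compact manifold with corners, and all four distances $d_i$ exceed $19$. Since $4/19^2<1/(3\pi^2)$, the inequality \eqref{cube} shows that the degree is zero.
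\end{proof}

\begin{defn}
A metric $g\in\RR(X)$ is \emph{stretched} if the classes resolved by its long bands generate $H^1(X;\Z)$. For such a metric, $L(g)$ is the smallest direct summand of $\HH(X)$ containing $j_N(H^1(N;\Z))$ for every long band $N$.
\end{defn}

\begin{lemma}\label{local}
Let $X$ be tight and let $g$ be stretched. Then $L(g)$ is a Lagrangian with reduction $U(X)$. If $g'\in\RR(X)$ dominates $g$, or is sufficiently close to $g$, then $g'$ is stretched and $L(g')=L(g)$.
\end{lemma}

\begin{proof}
Put $m=b_2(X)/2$. By Lemma~\ref{orthogonal}, $L(g)$ is isotropic, so its rank is at most $m$. Choose finitely many long bands which resolve a generating set of $H^1(X;\Z)$, and let $I\subset L(g)$ be spanned by the images of their maps $j_N$. The reduction of $I$ contains $U(X)$, which has dimension $m$. Hence $I$ and $L(g)$ both have rank $m$, and $L(g)$ reduces onto $U(X)$. The chosen bands are still long for $g'$. So $g'$ is stretched, and $L(g')$ is also the summand of rank $m$ containing $I$.
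\end{proof}

The geometric input to Theorem~\ref{welldef} is the next result, which is proved in Section~\ref{sec:stretch}.

\begin{proposition}\label{stretch}
Suppose that $\pi_1(X)$ is torsion-free. Let $a\in H^1(X;\Z)$, and let $g_t$, $t\in[0,1]$, be a path in $\RR(X)$. Then there is a path $g'_s$, $s\in[0,1]$, in $\RR(X)$ such that:
\begin{enumerate}
\item every $g'_s$ has a long band which resolves $a$;
\item every $g'_s$ dominates some $g_t$;
\item for $i=0,1$, the metric $g'_i$ dominates $g_i$ and is isotopic to it.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{welldef}]
Given a path $g_t$ in $\RR(X)$, apply Proposition~\ref{stretch} successively to the members of a basis of $H^1(X;\Z)$. A long band remains long for any dominating metric, so by (2) each step retains what the earlier steps achieved. The result is a path of stretched metrics whose endpoints dominate $g_0$ and $g_1$ and are isotopic to them.

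Taking $g_t$ constant, we see that every isotopy class contains a stretched metric. If $g_0$ and $g_1$ are themselves stretched, then Lemma~\ref{local} shows that $L$ is constant along the new path, and that its values at the ends are $L(g_0)$ and $L(g_1)$. So for any psc metric $g$ we may define $L(g)$ using any stretched metric isotopic to $g$. Diffeomorphisms carry long bands to long bands, which gives the last assertion.
\end{proof}

\section{Stretching along minimal hypersurfaces}\label{sec:stretch}

Let $\Sigma\subset X$ be a closed two-sided hypersurface, not necessarily connected, and let $e\colon\Sigma\times(-\delta,\delta)\to X$ be a collar with coordinate $r$. Given a metric $g$, put $u=1/|dr|$ and $\nu=u\nabla r$. Let $h$, $\mathrm{II}$ and $H=\operatorname{div}\nu$ be the induced metric, the second fundamental form and the mean curvature of the level sets of $r$. Using the flow lines of $\nu$ we can write $g=u^2dr^2+h$, and the Gauss equation and the variation of mean curvature give
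\begin{equation}\label{slicing}
R_g=Q-|\mathrm{II}|^2-H^2-2\nu(H),\qquad Q=R_h-2u^{-1}\Delta_hu .
\end{equation}
Let $\mu(r)\in(0,1]$ be a smooth function equal to $1$ outside a compact subinterval, and set
$$
g^\mu=g+(\mu^{-1}-1)\,u^2dr^2 .
$$
This metric dominates $g$. Passing from $g$ to $g^\mu$ leaves $h$ and $Q$ unchanged, and multiplies $\nu$, $\mathrm{II}$ and $H$ by $\sqrt\mu$. So \eqref{slicing} yields
\begin{equation}\label{linear}
R_{g^\mu}=\mu R_g+(1-\mu)Q-\mu'H/u .
\end{equation}

By a \emph{cutoff} we mean an even, compactly supported smooth function $\chi\colon(-\delta,\delta)\to[0,1]$ equal to $1$ near $0$. We call it \emph{suitable} for $(g,e)$ if
\begin{equation}\label{suitable}
\min(R_g,Q)-|\chi'H/u|>1\quad\text{on the support of }\chi .
\end{equation}
This is an open condition on $(g,e)$, and a convex condition on $\chi$. If $g\in\RR(X)$ and $\chi$ is suitable, then by \eqref{linear} the metrics
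$$
g[\chi,s]=g^{1-s\chi},\qquad 0\le s<1,
$$
all lie in $\RR(X)$. We may even use different values of $s$ on different components of $\Sigma$. Suppose that $\chi=1$ on $[-\delta',\delta']$. The \emph{central band} $\{|r|<\delta'\}$, with $\varphi=(r+\delta')/2\delta'$, has $|d\varphi|=\sqrt{1-s}/(2\delta'u)$ in the metric $g[\chi,s]$. It is therefore long when $s$ is close to $1$.

Now suppose that $\Sigma$ is a stable minimal hypersurface for $g\in\RR(X)$. On each component, let $w$ be the positive first eigenfunction of $-\Delta-|\mathrm{II}|^2-\Ric(\nu,\nu)$ with $L^2$ norm one, and let $\lambda\ge0$ be its eigenvalue. The \emph{standard collar} of $\Sigma$ is $e(y,r)=\exp_y(rw(y)\nu)$. We say that $\Sigma$ \emph{carries} $a$ if $a$ is Poincar\'e dual to an integral combination of its components.

\begin{lemma}\label{neck}
The standard collar admits a suitable cutoff. If $\pi_1(X)$ is torsion-free and $\Sigma$ carries $a$, then the central band resolves $a$.
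\end{lemma}

\begin{proof}
Along $\Sigma$ we have $u=w$, $H=0$ and $\nu(H)=\lambda$. So $Q\ge R_g>1$ there, by \eqref{slicing}. On a smaller collar we then have $\min(R_g,Q)>1+\epsilon$ and $|H/u|\le C|r|$, for some positive constants $\epsilon$ and $C$. Since $\int_0dr/r$ diverges, there is a cutoff supported in this smaller collar with $|r\chi'|<\epsilon/C$. It is suitable.

The inequality $Q>0$ says that $-2\Delta_hw+R_hw>0$. Hence the conformal Laplacian $-8\Delta_h+R_h$ is positive, and $\Sigma$ admits a psc metric. The fundamental group of each component is therefore a free product of a free group and finite groups \cite{GL83,Per}. The finite factors map trivially to $\pi_1(X)$. So the restriction of any homomorphism $\pi_1(X)\to\F$ factors through the free group, and lifts to $\Z$. Thus the central band satisfies \eqref{criterion}.
\end{proof}

We need three standard facts about integral $3$--cycles $T$ of least mass in the class dual to $a\neq0$; see \cite[\S\S 34--37]{Sim} for the first and third.
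\begin{enumerate}
\item[(M1)] Minimizers exist. The support of a minimizer is a smooth, closed, embedded, two-sided, stable minimal hypersurface, and it carries $a$.
\item[(M2)] In codimension one, the least mass in the class dual to $2a$ is twice that in the class dual to $a$ \cite[5.10]{Fed}. So the sum of two minimizers is again a minimizer in its class, and its support is the union of their supports.
\item[(M3)] If metrics $g_i$ converge smoothly to $g$, then a subsequence of minimizers $T_i$ for $g_i$ converges to a minimizer $T$ for $g$. The supports converge smoothly, possibly with multiplicity.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{stretch}]
We may assume $a\neq0$. Let $\mathcal S\subset\RR(X)$ be the set of metrics which dominate some $g_t$ and have a long band resolving $a$.

Let $\Sigma$ be a stable minimal hypersurface for $g_t$ which carries $a$, with its standard collar. Consider the metrics $g_t[\chi,s]$ for which $\chi$ is suitable and a central band is long. By Lemma~\ref{neck} such metrics exist and belong to $\mathcal S$. Any two of them are joined in $\mathcal S$: first increase $s$ to a common value very close to $1$, and then interpolate linearly between the cutoffs. They thus determine a path component $[t,\Sigma]$ of $\mathcal S$.

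\begin{claim}
(a) If $\Sigma\subset\Sigma'$ are stable minimal hypersurfaces for $g_t$, both carrying $a$, then $[t,\Sigma]=[t,\Sigma']$.

(b) Let $\Sigma_i$ and $\Sigma$ be stable minimal hypersurfaces for $g_{t_i}$ and $g_t$, carrying $a$. If $t_i\to t$, and $\Sigma_i\to\Sigma$ smoothly with multiplicity one, then $[t_i,\Sigma_i]=[t,\Sigma]$ for large $i$.
\end{claim}

\begin{proof}[Proof of Claim]
For (a), start with a metric $g_t[\chi,s]$ representing $[t,\Sigma']$, and lower $s$ to zero on the components of $\Sigma'\setminus\Sigma$. The central band around $\Sigma$ stays long.

For (b), the first eigenvalue on each component is simple, so the standard collars $e_i$ converge smoothly to the standard collar $e$. Fix $\chi$ and $s$ giving a representative of $[t,\Sigma]$. The suitability of $\chi$ and the length of the central band are open conditions on a pair consisting of a metric and a collar, whether or not the hypersurface is minimal. For large $i$, join $(t_i,e_i)$ to $(t,e)$ by a short path of parameters and collars. Both conditions hold along this path, and its central bands are isotopic to one another, so they all resolve $a$. The resulting path of metrics lies in $\mathcal S$.
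\end{proof}

Let $T$ be a minimizer for $g_t$. By (M2) and part (a), the component $[t]=[t,\spt T]$ does not depend on the choice of $T$. We show that it is a locally constant function of $t$. Let $t_i\to t$, and pass to a subsequence with $T_i\to T$ as in (M3). Since the supports are embedded and $\spt T$ is two-sided, each component of $\spt T_i$ is a single-valued graph over a component of $\spt T$. Choose one such graph over each component, and call their union $\Sigma_i$. It is isotopic to $\spt T$, and hence carries $a$. By the Claim,
$$
[t_i]=[t_i,\Sigma_i]=[t,\spt T]=[t]
$$
for large $i$. This proves local constancy, so $[0]=[1]$.

There is therefore a path in $\mathcal S$ from a metric $g_0[\chi_0,s_0]$ to a metric $g_1[\chi_1,s_1]$. It satisfies (1) and (2) by the definition of $\mathcal S$, and the isotopies in (3) are obtained by lowering $s_0$ and $s_1$ to zero.
\end{proof}

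\section{Calculation for boundaries of handlebodies}\label{sec:calc}

A \emph{$2$--handlebody} will mean a compact connected oriented $5$--manifold $W$, built from one $0$--handle and handles of index $1$ and $2$. Let $X=\partial W$. The dual handles have index at least $3$, so $\pi_1(X)\to\pi_1(W)$ is an isomorphism and $H_2(X)\to H_2(W)$ is onto. Hence
$$
L_W=\Hom(H_2(W;\Z),\Z)
$$
is a direct summand of $\HH(X)$. It is isotropic because its elements extend over $W$. Comparing Euler characteristics gives $b_2(X)=2b_2(W)$, so it is a Lagrangian.

The manifold $X$ is obtained from $S^4$ by surgeries of codimension at least $3$. Starting from the round metric, the construction of Gromov and Lawson \cite{GL80} gives a psc metric $g_W$ on $X$. This metric extends to a psc metric on $W$ which is a product near the boundary \cite{Gaj}. By Chernysh's theorem \cite[Theorem 1.2]{EF}, such a surgery is a well-defined operation on isotopy classes of psc metrics. It depends only on the isotopy class of the framed sphere, and surgeries on disjoint spheres commute. In particular the handle decomposition determines $g_W$ up to isotopy.

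\begin{theorem}\label{calc}
If $X=\partial W$ is tight, then $L(g_W)=L_W$.
\end{theorem}

\begin{proof}
Fix a Riemannian metric on $W$.

\begin{claim}
For every $\epsilon>0$ there are a metric $g\in\RR(X)$ isotopic to $g_W$ and a smooth map $F\colon X\to W$, homotopic to the inclusion, with $|dF|_g<\epsilon$.
\end{claim}

\begin{proof}[Proof of Claim]
We prove the same statement for the boundary $X'$ of each partial handlebody, by induction. For the $0$--handle, take the unit sphere and a constant map. Suppose that the next handle has index $j\in\{1,2\}$ and is attached along $S=S^{j-1}\subset X'$. By induction we have $g$ and $F$ on $X'$ with $|dF|$ as small as we wish. At the cost of tripling this bound, we may assume that $F$ is constant on the normal discs of a thin tube around $S$.

The first step of the Gromov--Lawson construction takes place inside this tube. It replaces $g$, away from $S$, by the metric induced on a hypersurface of $X'\times\R$, which ends in a cylinder over the boundary of a tube of very small radius $\delta$. The loss of scalar curvature can be made arbitrarily small \cite[\S3]{EF}. The projection to $X'$ does not increase lengths, so the bound on $dF$ is preserved. Next, along a long cylinder, the metric on the cross-section is deformed slowly to the product of $S$ with a round $S^{4-j}$ of radius $\delta$. On this cylinder we take $F$ to be the projection to $S$ followed by $F|_S$. For small $\delta$ this at most doubles the bound.

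It remains to cap off with $D^j\times S^{4-j}$. Extend $F|_S$ to a smooth map $f\colon D^j\to W$, radially constant near the boundary, by following the homotopy from $F$ to the inclusion and then the core of the handle. Define $F$ on the cap to be the projection to $D^j$ followed by $f$. The new map is again homotopic to the inclusion. If $j=1$, we make $df$ small by taking the interval to be long. If $j=2$, we first let the length of the circle $S$ grow slowly along a further cylinder, on which $F$ does not change. We then use a large multiple of a fixed non-negatively curved metric on $D^2$ with product boundary. The factor $S^{4-j}$ has scalar curvature at least $2/\delta^2$, so the scalar curvature stays above $1$. Scaling these enlargements back down gives an isotopy to the usual surgery metric.
\end{proof}

Let $\rho\colon W\to K$ be a homotopy equivalence to a finite simplicial $2$--complex. Represent $a\in H^1(W;\Z)=H^1(X;\Z)$ by a piecewise linear map $v\colon K\to S^1$. Over a small open arc $J\subset S^1$ in general position, $v^{-1}(J)$ is the product of $J$ with a graph. Every mod $p$ class in degree one on $v^{-1}(J)$ therefore lifts to an integral class. Choose a smaller open arc $J'$ and a smooth approximation $\tilde v$ to $v\rho$, such that $\widehat N=\tilde v^{-1}(J')$ lies in $(v\rho)^{-1}(J)$. Identifying $J'$ with $(0,1)$ makes $\widehat N$ a band in $W$, and it satisfies \eqref{criterion}.

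Do this for each member of a basis of $H^1(W;\Z)$, and then apply the Claim with $\epsilon$ small. The bands $N=F^{-1}(\widehat N)$ are long for $g$, and they resolve the members of the basis. So $g$ is stretched. The classes
$$
j_N(F^*\eta)=F^*j_{\widehat N}(\eta),\qquad \eta\in H^1(\widehat N;\Z),
$$
lie in both $L(g)$ and $L_W$. Their reductions span a space containing $U(X)$, so they generate a lattice of rank at least $b_2(X)/2$. The two Lagrangians are therefore equal.
\end{proof}

\section{The moduli space of positive scalar curvature metrics}\label{sec:moduli}

Since $\psc(X)$ is locally path connected, the components of $\mpsc(X)$ correspond to the orbits of $\diff(X)$ on the set of isotopy classes. We include orientation-reversing maps in $\diff(X)$. The \emph{stabilization} of a psc metric on $X$ is the metric on $X\#(S^2\times S^2)$ obtained by surgery on a small trivial circle with the untwisted framing.

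\begin{theorem}\label{main}
For every $n$ there is a closed spin $4$--manifold $X$, with torsion-free fundamental group, which carries $n$ psc metrics with the following properties.
\begin{enumerate}
\item They are mutually concordant.
\item They lie in $n$ different components of $\mpsc(X)$.
\item Their stabilizations lie in one component of $\mpsc(X\#(S^2\times S^2))$.
\end{enumerate}
\end{theorem}

The metrics will be of the form $g_W$, for $n$ different $2$--handlebodies with the same boundary. Assume $n\ge2$, put $k=4(n-1)$, and fix a prime $p>3^k+1$.

\subsection{Construction of examples}

Let $Y$ be the Seifert fibered $3$--manifold over $S^2$ with three exceptional fibers, with invariants $(p,-1)$, $(p,-1)$ and $(p,3)$. In terms of the exceptional fibers $c_i$, its fundamental group is
$$
G=\langle c_1,c_2,c_3\mid c_1^p=c_2^p=c_3^p,\ \ c_1c_2=c_3^3\rangle .
$$
The base orbifold is hyperbolic, so $Y$ is aspherical. The relations give $H_1(Y)=(\Z/p)^2$, with basis $c_1,c_2$.

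We use a vertical Heegaard splitting $Y=V\cup V'$ of genus two. The handlebody $V$ is a neighborhood of the first two exceptional fibers and of a horizontal arc $\tau$ joining them. Its complement $V'$ consists of a fibered solid torus around the third fiber and one $1$--handle, whose cocore is the part of the vertical annulus through $\tau$ lying outside $V$. Because the first invariant is $(p,-1)$, there is a section curve on the torus around the first fiber which is homotopic to that fiber. It can be placed on the Heegaard surface so that it runs once over the $1$--handle. With a base point on this curve, we obtain free bases
$$
x,y\ \text{ of }\ \pi_1(V),\qquad x,z\ \text{ of }\ \pi_1(V'),
$$
where $x=c_1$, and $y$ and $z$ are conjugate to $c_2$ and $c_3$. Each pair generates $G$, and
\begin{equation}\label{three}
3z=x+y\quad\text{in }H_1(Y).
\end{equation}

Let $\Pi=G\times\Z^k=\pi_1(Y\times T^k)$. This group is torsion-free. For any sequence $w=(w_1,\dots,w_k)$ with each $w_i\in\{y,z\}$, it is the quotient of the free product of $G$ with the free group on $t_1,\dots,t_k$ by the relators
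\begin{equation}\label{relators}
[t_i,t_l]\quad(i<l),\qquad [t_i,x],\qquad [t_i,w_i].
\end{equation}
Let $Y_0$ be $Y$ minus an open ball. Then $Y_0\times D^2$ is a $2$--handlebody. Let $W(w)$ be a spin manifold obtained from it by attaching $1$--handles $t_1,\dots,t_k$, and then $2$--handles along loops representing the relators \eqref{relators}. By an \emph{isomorphism} between such manifolds, or between their boundaries, we mean a diffeomorphism which preserves the orientation, the spin structure, and the identification of the fundamental group with $\Pi$ up to conjugation.

\begin{lemma}\label{swap}
Up to isomorphism, $W(w)$ depends only on the number of indices $i$ with $w_i=z$.
\end{lemma}

\begin{proof}
First keep $w$ fixed. The manifold $Y_0\times D^2$ has one spin structure for each orientation, and reflection in $D^2$ exchanges them. The possible extensions of the spin structure over the $1$--handles are related by twisting those handles. Homotopic circles in a $4$--manifold are isotopic, and the framing of each $2$--handle is determined by the requirement that the spin structure extend. So $W(w)$ is well defined up to isomorphism.

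For the same reason, we may replace one relator by any word which is equal to it in the group defined by the remaining relators. Indeed, this is just an isotopy of its attaching circle in the boundary of the rest of the handlebody. Suppose that $w_i=y$ and $w_l=z$, and write $t=t_i$, $t'=t_l$. Keep the relators $[t,t']$, $[t,x]$ and $[t',x]$ fixed, and change the other two as follows:
$$
\big([t,y],[t',z]\big)\to\big([tt',y],[t',z]\big)\to\big([tt',y],[t^{-1},z]\big)\to\big([t',y],[t^{-1},z]\big).
$$
Each step is permitted. In the three steps the relators left untouched imply, respectively, that $t'$, $tt'$ and $t$ commute with $G$, $t$ and $t'$. Finally, $[t^{-1},z]$ is conjugate to $[t,z]^{-1}$, and so gives the same attaching circle as $[t,z]$. We have thus exchanged $w_i$ and $w_l$.
\end{proof}

For $0\le j\le k$, write $W_j=W(w)$, where $w_i=z$ for $i\le j$ and $w_i=y$ for $i>j$. We fix handle decompositions of the $W_j$ which agree on $Y_0\times D^2$ and on the $1$--handles $t_i$. Fix a spin structure on $Y\times T^2$, and let $\zeta\in\Omega_5^{\mathrm{Spin}}(B\Pi)$ be the class of the inclusion $Y\times T^2\to Y\times T^k=B\Pi$ given by $t_1$ and $t_2$.

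\begin{proposition}\label{exchange}
For $j\le k-2$, and for either choice of sign, there is an isomorphism $\partial W_j\to\partial W_{j+2}$ such that the closed manifold $W_j\cup-W_{j+2}$ represents $\pm\zeta$.
\end{proposition}

\begin{proof}
Let $Z=\pm(Y\times T^2)$, with the chosen sign. Give $Y$ the handle decomposition coming from the Heegaard splitting, with $1$--handles $x,y$ and dual $1$--handles $x,z$. Give $T^2$ its usual decomposition, and $Z$ the product decomposition. Let $W\subset Z$ be the union of the handles of index at most $2$. The products with the $0$--handle of $T^2$ contribute $Y_0\times D^2$. The remaining handles of $W$ are the $1$--handles $t_1,t_2$ and $2$--handles attached along
$$
[t_1,t_2],\qquad[t_i,x],\qquad[t_i,y]\qquad(i=1,2).
$$
Write $Z=W\cup-W'$. Turned upside down, the handles of $W'$ are those of index at most $2$ in the product of the dual decompositions. So $W'$ has the same description as $W$, with $z$ in place of $y$. The common boundary $M$ of $W$ and $W'$ has fundamental group $G\times\Z^2$, and its inclusions into $W$, $W'$ and $Z$ induce isomorphisms on $\pi_1$.

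Choose $w_3,\dots,w_k$ with exactly $j$ of them equal to $z$. Form a spin cobordism $C$ by attaching to $M\times[0,1]$ the $1$--handles $t_3,\dots,t_k$, and $2$--handles for those relators \eqref{relators} which involve them. Then
$$
W\cup C=W(y,y,w_3,\dots,w_k),\qquad W'\cup C=W(z,z,w_3,\dots,w_k).
$$
By Lemma~\ref{swap} these are isomorphic to $W_j$ and $W_{j+2}$, and by construction they have the same boundary. Their union is $W\cup C\cup-C\cup-W'$. Attaching $C\times[0,1]$ to $Z\times[0,1]$, along a collar of $M$ in $Z\times\{1\}$, gives a spin bordism over $B\Pi$ from $Z$ to this union.
\end{proof}

Put $X=\partial W_0$. Apply Proposition~\ref{exchange} for $j=0,2,\dots,k-2$, with alternating signs. This identifies $X$ with $\partial W_j$ for every even $j$. For three fillings of $X$ over $B\Pi$, the class of $W\cup-W''$ is the sum of the classes of $W\cup-W'$ and $W'\cup-W''$. Hence
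\begin{equation}\label{null}
[W_0\cup-W_j]=0\in\Omega_5^{\mathrm{Spin}}(B\Pi)\qquad\text{for }j=0,4,\dots,k .
\end{equation}
For these $n$ values of $j$, let $g_j$ be the metric $g_{W_j}$, regarded as a metric on $X$.

\subsection{The bias of a metric}

Let $a_1,\dots,a_k\in H^1(X;\Z)$ be dual to $t_1,\dots,t_k$. Let $\xi_1,\xi_2\in H^1(X;\F)$ be the classes which vanish on the $t_i$ and are dual to $x,y$. Then $U(X)$ is spanned by the $m=\binom k2+2k$ products
\begin{equation}\label{basis}
a_i\cup a_l\quad(i<l),\qquad a_i\cup\xi_1,\qquad a_i\cup\xi_2 .
\end{equation}

A $2$--handle attached along a commutator $[s,s']$ determines a map of a torus into $W_j$. Since $H_2(Y_0)=0$, the $m$ tori coming from the relators \eqref{relators} form a basis of $H_2(W_j;\Z)$. The value of a product $a\cup\xi$ on the torus for $[s,s']$ is $a(s)\xi(s')-a(s')\xi(s)$. So the matrix obtained by evaluating the classes \eqref{basis} on these tori is block diagonal. It consists of an identity block and, for each $i$, the block
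$$
\begin{pmatrix}1&\xi_1(w_i)\\0&\xi_2(w_i)\end{pmatrix}.
$$
Now $\xi_2(y)=1$, while $\xi_2(z)=3^{-1}$ by \eqref{three}. The determinant of the whole matrix is therefore
\begin{equation}\label{det}
3^{-j}\in\F^\times .
\end{equation}
In particular the classes \eqref{basis} are a basis of $U(X)$. Since $b_2(X)=2b_2(W_0)=2m$, the manifold $X$ is tight.

\begin{defn}
Let $g$ be a psc metric on $X$. An integral basis of $L(g)$ reduces to a basis of $U(X)$. The \emph{bias} $b(g)\in\F^\times/\{\pm1\}$ is the determinant of the matrix which expresses the classes \eqref{basis} in that basis.
\end{defn}

A change of integral basis has determinant $\pm1$, so the bias is well defined. By Theorem~\ref{welldef} it depends only on the isotopy class of $g$.

\begin{lemma}\label{diffeo}
For every diffeomorphism $f$ of $X$, we have $b(f^*g)=b(g)$.
\end{lemma}

\begin{proof}
Since $L(f^*g)=f^*L(g)$, it is enough to show that $f^*$ has determinant $\pm1$ on $U(X)$. Put $A=H^1(X;\Z)\otimes\F$ and $E=H^1(X;\F)/A$. The determinant of $f^*$ on $A$ is $\pm1$; let $d$ be its determinant on the $2$--dimensional space $E$. As \eqref{basis} is a basis, $U(X)$ is naturally an extension of $A\otimes E$ by $\bigwedge^2A$. So the determinant on $U(X)$ is $\pm d^k$.

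The automorphism of $\Pi$ induced by $f$ is realized by a homotopy self-equivalence of the closed aspherical manifold $Y\times T^k$. Hence $f^*$ preserves, up to sign, the pairing on $E$ given by
$$
(\xi,\xi')\mapsto\big\langle\xi\cup\beta\xi'\cup a_1\cup\dots\cup a_k,\,[Y\times T^k]\big\rangle,
$$
where $\beta$ is the Bockstein. This is the linking form of $Y$, and it is non-degenerate because $H_1(Y)=(\Z/p)^2$. Taking determinants gives $d^2=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of (1)]
We use the relative form of the Gromov--Lawson bordism argument; compare \cite{Sto} and \cite[\S5]{Rub}. The manifold $W_0\sqcup-W_j$ has a psc metric which is a product near the boundary, with boundary values $g_0$ and $g_j$. By \eqref{null}, there is a $6$--dimensional spin bordism $B$ over $B\Pi$, relative to the boundary, from this manifold to $X\times[0,1]$. The map $X\times[0,1]\to B\Pi$ is an isomorphism on $\pi_1$. So after surgery on finitely many circles and $2$--spheres in the interior of $B$, the pair $(B,X\times[0,1])$ is $2$--connected. Then $B$ is built from $X\times[0,1]$ with handles of index at least $3$ \cite{Wall}.

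Reading this decomposition backwards, we obtain $X\times[0,1]$ from $W_0\sqcup-W_j$ by interior surgeries of codimension at least $3$. These preserve positive scalar curvature and do not affect the metric near the boundary. So each $g_j$ is concordant to $g_0$.
\end{proof}

\begin{proof}[Proof of (2)]
By Theorem~\ref{calc}, $L(g_j)=L_{W_j}$. This lattice has a basis dual to the tori in $W_j$, so \eqref{det} says that
$$
b(g_j)=\pm3^{-j}.
$$
These values are distinct for $j=0,4,\dots,k$, because $p>3^k+1$. By Theorem~\ref{welldef} and Lemma~\ref{diffeo}, the bias is constant on each component of $\mpsc(X)$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $W_j^+$ be $W_j$ with one more $2$--handle, attached along the trivial relator with the spin framing. The metric $g_{W_j^+}$ is the stabilization of $g_{W_j}$. For $j\ge1$, the word $[t_j,y]$ is trivial in the group defined by the relators of $W_j$. So we may replace the trivial relator by $[t_j,y]$. After that $[t_j,z]$ is a consequence of the other relators, and may be replaced by the trivial one. This turns $W_j^+$ into $W_{j-1}^+$.

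Each of the two replacements is an isotopy of one framed circle in the boundary of the rest of the handlebody. By the properties of surgery recalled in Section~\ref{sec:calc}, the resulting diffeomorphism $\partial W_j^+\to\partial W_{j-1}^+$ matches the isotopy classes of the two metrics. Thus every stabilized metric lies in the same component of the moduli space as that of $g_0$.
\end{proof}

\section{Concluding remarks}

The phenomenon in Theorem~\ref{main} depends on dimension $4$. In dimensions $6$ and higher, Frenck \cite{Fre} has shown that the isotopy class of the surgery metric on the boundary of such a handlebody depends only on the bordism class of the handlebody relative to its boundary. The analogue of \eqref{null} would then make the metrics isotopic. In our setting it is the intersection form on $2$--spheres which prevents this. A summand $S^2\times S^2$ raises $b_2$ without enlarging $U(X)$, so that the long bands need no longer determine a Lagrangian, and part (3) of the theorem shows that the invariant is then really lost.

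The calculation \eqref{det} and the proof of Lemma~\ref{diffeo} also show that the handlebodies $W_0,W_4,\dots,W_k$ are pairwise not homotopy equivalent. In these examples, then, the component of the moduli space remembers homotopy-theoretic information about a $2$--complex which is forgotten both by the smooth $4$--manifold and by the concordance class of the metric.

The bias takes finitely many values, and we do not know whether a single concordance class on a closed $4$--manifold can meet infinitely many components of $\mpsc$. Our construction also needs $H^1(X;\Z)\neq0$ in order to produce hypersurfaces. It gives no information about simply connected manifolds, or about the spun lens spaces discussed at the end of \cite{Rub}.

\end{document}
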